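\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\jb}[1]{\langle #1\rangle}

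\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bfseries Selection of pulled fronts: time-periodic invasion,\\[2pt] patterned wakes, and sharp asymptotics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that marginally stable pulled fronts in semilinear parabolic systems attract open sets of steep initial data. The front may be stationary or time-periodic in the comoving frame, it may leave behind a stable equilibrium or a diffusively stable wave train, and it may lie at the transition to pushed fronts. Solutions converge to a logarithmically delayed front at the optimal rate $1/t$. For generic fronts we also obtain the universal $t^{-1/2}$ corrections to position and phase. Earlier general selection theorems for pulled fronts required a stationary front with a generic tail and a constant wake, and gave closeness rather than convergence. We verify our assumptions for the complex Ginzburg--Landau equation with small dispersion. The proof combines a reflection argument in the leading edge, decay modulo symmetries at the interface, and an energy inequality for the wavelength in the wake.
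\end{abstract}

\section{Introduction}

A localized disturbance of an unstable state grows and spreads, and the spreading is often organized by a front. Fronts typically exist for a continuum of speeds and, when they leave a pattern behind, for a continuum of wavenumbers. Steep initial data, for instance data that vanish on a half line, single out one member of this family. The \emph{marginal stability conjecture} \cite{DL,vS,AHS} predicts that this is the front whose linearization is marginally stable in an optimally weighted space.

The front is called \emph{pulled} when the marginal spectrum comes from the unstable state ahead of it. It then travels at the linear spreading speed $c_*$, and its tail decays at an exponential rate $\eta$ that is also determined by the linearization. In the comoving frame the marginal mode may be steady or oscillatory, so that the front is stationary, case (S), or time-periodic, case (P). The second case is the typical one in pattern formation.

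\textbf{Equations with a comparison principle.} For the Fisher--KPP equation, Bramson \cite{Br} proved convergence to the critical front with a delay $\frac{3}{2\eta}\log t$; see \cite{HNRR} for a PDE approach. The next term, of order $t^{-1/2}$, was established in \cite{NRR}, and further terms in \cite{Gr}. At the transition to pushed fronts the delay is $\frac1{2\eta}\log t$ \cite{Gi,AHR}. Formal asymptotics predict that the logarithmic and $t^{-1/2}$ terms are universal, both in case (S) \cite{EvS} and in case (P) \cite{SSEvS}.

\textbf{General systems.} Avery and Scheel \cite{AS} proved the conjecture in case (S) for scalar equations of any order, and Avery \cite{Av} extended their theorem to systems. Both results assume an exponentially stable constant state in the wake and a tail of the form $xe^{-\eta x}$. They show that for each $\eps>0$ an open set of data eventually stays $\eps$-close to the delayed front. Selection at the transition to pushed fronts is posed in \cite[Conjecture 5.6]{AHS}.

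For fronts that create patterns, selection has been proved for pushed fronts in the FitzHugh--Nagumo system \cite{ACR}. Pulled fronts with a diffusively stable wake are known to be stable under perturbations that do not change their tail, in the Ginzburg--Landau equation \cite{ASGL} and in the FitzHugh--Nagumo system \cite{ACRS1,ACRS2}. Their selection is open even for the real Ginzburg--Landau equation \cite[\S1.2]{AHS}. We know of no selection theorem for pulled fronts in case (P). Our main result removes these restrictions for strictly parabolic systems.

\begin{thm*}
Marginally stable pulled fronts are selected in both cases (S) and (P), with a stable equilibrium or a diffusively stable wave train in the wake, including at the transition to pushed fronts. An open set of steep initial data converges to the front, with the predicted asymptotics for its position and phase.
\end{thm*}

\subsection{Setup and main results}

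We consider systems
\begin{equation}\label{e:lab}
u_t=\cP(\partial_x)u+f(u),\qquad u(x,t)\in\R^d,\qquad \cP(\nu)=\sum_{k=1}^{2m}P_k\nu^k,
\end{equation}
where the $P_k$ are real matrices, the eigenvalues of $(-1)^mP_{2m}$ have negative real parts, and $f$ is smooth with $f(0)=0$. We work in the frame moving with speed $c_*$, where
\begin{equation}\label{e:eq}
u_t=\cP_*(\partial_x)u+f(u),\qquad \cP_*(\nu)=\cP(\nu)+c_*\nu .
\end{equation}

\begin{hyp}[Linear spreading speed]\label{h:1}
There are $c_*,k_*,\omega_*\in\R$ and $\eta>0$, with either $k_*=\omega_*=0$ (case (S)) or $\omega_*\neq0$ (case (P)), such that $S(\nu)=\cP_*(\nu-\eta)+f'(0)$ has the following properties.
\begin{itemize}
\item[(i)] The number $i\omega_*$ is an algebraically simple eigenvalue of $S(ik_*)$. It continues to an eigenvalue $i\omega_*+\Lambda(\ell)$ of $S(ik_*+i\ell)$ with $\Lambda(\ell)=-\alpha\ell^2+O(\ell^3)$ and $\Re\alpha>0$.
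\item[(ii)] If $k\in\R$ and $\lambda$ is an eigenvalue of $S(ik)$ with $\Re\lambda\ge0$, then $(k,\lambda)=\pm(k_*,i\omega_*)$.
\end{itemize}
\end{hyp}

Let $\ee(\ell)=\ee_0+i\ell\ee_1+O(\ell^2)$ and $\ee^*(\ell)$ be analytic right and left eigenvectors for this branch, with $\ee^*\ee=1$. In case (S), $\alpha$ is real, and we take $\ee(-\ell)=\overline{\ee(\ell)}$ for real $\ell$.

\begin{hyp}[Existence of a critical front]\label{h:2}
Equation \eqref{e:eq} has a bounded solution $q(x,t)$ that is independent of $t$ in case (S), and has a period $t_*\in\frac{2\pi}{|\omega_*|}\mathbb N$ in case (P). For some solution $u_-$, some $\eta_0>0$ and some $(a,b)\ne(0,0)$, real in case (S), we have uniformly in $t$
\begin{align}
q(x,t)&=u_-(x,t)+O(e^{\eta_0x}),&&x\to-\infty,\notag\\
e^{\eta x}q(x,t)&=\Re\big[e^{i(k_*x+\omega_*t)}\big((a+bx)\ee_0+b\ee_1\big)\big]+O(e^{-\eta_0x}),&&x\to+\infty.\label{e:tail}
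\end{align}
\end{hyp}

In case (S) we put $t_*=1$. If $b\neq0$, which is the generic situation, we set $p=1$ and $b_p=b$. If $b=0$, which marks the transition to pushed fronts, we set $p=0$ and $b_p=a$.

\begin{hyp}[Stability in the wake]\label{h:3}
One of the following holds.
\begin{itemize}
\item[(W1)] The state $u_-$ is constant, and for every $k\in\R$ the eigenvalues of $\cP_*(ik)+f'(u_-)$ have negative real parts.
\item[(W2)] The state $u_-=\Phi(x-c_\mathrm{ph}t)$ is a nonconstant wave train, of period one after rescaling $x$. Let $\cL_-=\cP_*(\partial_y)+c_\mathrm{ph}\partial_y+f'(\Phi)$. The Bloch operators $\cL_\ell=e^{-i\ell y}\cL_-e^{i\ell y}$, $|\ell|\le\pi$, on $1$-periodic functions have spectrum in $\Re\lambda<0$, except for an algebraically simple eigenvalue $0$ at $\ell=0$. This eigenvalue continues as
\[
\lambda_-(\ell)=i(c_\mathrm{ph}-c_\mathrm{g})\ell-d_-\ell^2+O(\ell^3),\qquad d_->0,\quad c_\mathrm{g}<0 .
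\]
\end{itemize}
\end{hyp}

Condition (W2) is diffusive spectral stability, with a group velocity $c_\mathrm g$ that points away from the interface. We put $\kappa=0$ under (W1). Under (W2), $\kappa$ denotes any sufficiently small positive number.

\begin{hyp}[Only symmetry modes are neutral]\label{h:4}
Let $w$ solve $w_t=\cP_*(\partial_x)w+f'(q)w$ with $w(\cdot,t+t_*)=zw(\cdot,t)$ and $|z|\ge1$. Suppose that $w=O(e^{-\kappa x})$ as $x\to-\infty$, and that $w=O(e^{-(\eta-\mu)x})$ as $x\to+\infty$ for every $\mu>0$. Then $w$ is a linear combination of $q_x$ and $q_t$.
\end{hyp}

The assumptions of \cite{AS,Av} imply these hypotheses with (S), (W1) and $p=1$; see Section \ref{s:disc}.

Our initial data are perturbations of the front with its tail cut off. We call a real function $\chi\in C^\infty(\R)$ \emph{admissible} if $\chi=1$ on $(-\infty,0]$, $\chi(r)=0$ for large $r$, and
\[
\int_0^\infty r^{2p}\chi(r)e^{-\xi r^2/\alpha}\,dr\ne0\qquad\text{for all }\xi\ge0.
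\]
If $\alpha$ is real, every nonnegative cutoff is admissible. For any $\alpha$, the function $e^{-r^2}$ gives a constant multiple of $(1+\xi/\alpha)^{-p-1/2}$. Hence every cutoff close to $e^{-r^2}$ in $L^\infty(\R_+)\cap L^1(\R_+,r^{2p}dr)$ is admissible. With $\jb x=(1+x^2)^{1/2}$, define
\[
\|u\|_{\mathcal X}=\|(1+e^{\eta x})u\|_{L^\infty}+\|\jb x^pe^{\eta x}u\|_{L^1},\qquad
\rho_N(x)=\begin{cases}e^{-\kappa x},&x\le0,\\ \jb x^Ne^{-\eta x},&x\ge0.\end{cases}
\]
Under (W2) we add the term $\|u\|_{L^2}$ to $\|u\|_{\mathcal X}$.

\begin{thm}\label{t:main}
Assume Hypotheses \ref{h:1}--\ref{h:4}, let $\chi$ be admissible, and let $L$ be sufficiently large. If
\begin{equation}\label{e:data}
\|u_0-\chi(\cdot/L)\,q(\cdot,0)\|_{\mathcal X}<L^{-2},
\end{equation}
then the solution of \eqref{e:eq} with data $u_0$ is global and bounded. There are Lipschitz functions $\sigma(t)$ and $\tau(t)$, with $\tau=0$ in case (S), such that the following hold.
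\begin{itemize}
\item[(i)] For all $x\in\R$ and $t\ge0$,
\[
|u(x+\sigma(t),t)-q(x,t-\tau(t))|\le\frac{C}{t+L^2}\,\rho_{p+2}(x).
\]
\item[(ii)] The phase $\phi(t)=k_*\sigma(t)+\omega_*\tau(t)$ has a limit $\phi_\infty$ as $t\to\infty$, and for some $\sigma_\infty\in\R$,
\[
\sigma(t)=-\frac{2p+1}{2\eta}\log t+\sigma_\infty+o(1).
\]
\item[(iii)] If $p=1$ and $x^2e^{\eta x}u_0\in L^1$, then
\begin{align*}
\sigma(t)&=-\frac{3}{2\eta}\log t+\sigma_\infty-\frac{3\sqrt\pi}{\eta^2}\,\Re\frac1{\sqrt{\alpha t}}+o(t^{-1/2}),\\
\phi(t)&=\phi_\infty+\frac{3\sqrt\pi}{\eta}\,\Im\frac1{\sqrt{\alpha t}}+o(t^{-1/2}).
\end{align*}
\item[(iv)] Under (W2), the wavenumber of $\Phi$ is selected throughout the wake. There are functions $\vartheta(\cdot,t)\in C^1(\R)$ with $\|\vartheta_x(\cdot,t)-1\|_{L^\infty}\to0$ such that, uniformly in $x\le\sigma(t)$,
\[
|u(x,t)-\Phi(\vartheta(x,t))|\le Ce^{\eta_0(x-\sigma(t))}+o(1)\qquad\text{as }t\to\infty.
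\]
\end{itemize}
\end{thm}

The set \eqref{e:data} is open and contains data that vanish for large $x$. Under (W1), the convergence in (i) is uniform on $\R$, and the norm of $\mathcal X$ is weaker than the norm used in \cite{AS,Av}. The case (S), (W1), $p=0$ is the selection statement of \cite[Conjecture 5.6]{AHS}, under the nondegeneracy condition contained in Hypothesis \ref{h:4}. Part (iii) confirms the predictions of \cite{EvS,SSEvS}.

\begin{remark}
No other choice of shifts improves the rate in (i). By \eqref{e:imm} below, an error $o(1/t)$ would force increments $o(1/t)$ of the position over one period, contradicting (ii). For $p=1$, part (i) makes $\jb x^{-1}e^{\eta x}(u-q)$ small on $0\le x\ll\sqrt t$. Some such restriction on $x$ is needed, also in the weighted estimate of \cite[Theorem 1]{AS}: at a fixed time $e^{\eta x}u$ is bounded, while $e^{\eta x}q$ grows linearly.
\end{remark}

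The hypotheses can be verified in a basic model of oscillatory media.

\begin{thm}\label{t:cgl}
For all sufficiently small $\beta_1,\beta_2\in\R$, the equation
\begin{equation}\label{e:cgl}
U_t=(1+i\beta_1)U_{xx}+U-(1+i\beta_2)|U|^2U,\qquad U\in\mathbb C,
\end{equation}
has a front $e^{i\beta_1t}Q(x-c_*t)$ with $c_*=2(1+\beta_1^2)^{1/2}$ that connects a plane wave to zero. In the variable $u=e^{ix}U\in\R^2$, this front satisfies Hypotheses \ref{h:1}--\ref{h:4} with (P), (W2), $p=1$ and $\alpha=1+i\beta_1$. It is therefore selected by an open set of complex-valued steep initial data.
\end{thm}

\subsection{Overview and preliminaries}\label{s:prelim}

\textbf{Sketch of the proof.} At each integer time $j$ we compare the solution with a suitable translate of the front. We show by induction that the difference is at most $K\rho_{p+2}/(j+L^2)$ for a large constant $K$.

Ahead of the front, the equation is linear with a localized source, and can be solved exactly. An odd ($p=1$) or even ($p=0$) reflection at the interface cancels the main effect of the source. This shows that the part of the error proportional to $K$ is bounded by $\rho_{p+1}$, and it identifies the position of the front. At the interface, perturbations bounded by $\rho_{p+1}$ decay modulo translations. Together these two facts reproduce the inductive bound.

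In a patterned wake, the delay produces a phase shift that is in general unbounded. We therefore control only the local wavelength, by an $L^2$ energy inequality that needs no decay in time.

Several ideas come from earlier work. Data with a tail that is already wide were used in \cite{AS}. The reflection implements the absorbing boundary of \cite{EvS,HNRR}, and testing against decaying exponentials is in the spirit of \cite{BBD}. A weight in the wake is combined with unweighted bounds in \cite{ES}. Modulated coordinates for wave trains are developed in \cite{DSSS,JNRZ}.

\textbf{Outline.} Section \ref{s:lin} contains the linear estimates. Sections \ref{s:edge} and \ref{s:wake} treat the leading edge and the wake. We close the induction in Section \ref{s:stab}, compute the $t^{-1/2}$ terms in Section \ref{s:corr}, and discuss examples and limitations in Section \ref{s:disc}.

\textbf{Normalizations.} We rescale time so that $t_*=1$; then $e^{i\omega_*}=1$. We cut off $f$ outside the ball of radius $\|q\|_\infty+2\|u_-\|_\infty+2$. All solutions are then global, and we shall see that $u$ stays in this ball. Constants $C,c>0$ may depend on the equation, the front, $\kappa$ and $\chi$. They do not depend on time, on $L$, or on the parameters $K$ and $n$ below, unless a subscript says so.

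\textbf{Function spaces.} Let $X_N$ have the norm $\|w\|_N=\|w/\rho_N\|_{L^\infty}$. The space $X_\loc$ is defined in the same way, with $e^{-(\eta-\mu)x}$ in place of $\rho_N$ on $x\ge0$. The small number $\mu>0$ is fixed in Lemma \ref{l:fred}.

The kernel of $e^{t\cP_*(\partial_x)}$ decays faster than any exponential. Hence, on bounded time intervals, $w_t=\cP_*(\partial_x)w+B(x,t)w+g$ with bounded $B$ obeys the usual estimates, including smoothing by $2m-1$ derivatives. This holds in $L^2$ and in $L^\infty$, with any weight whose logarithm is Lipschitz. We use these \emph{short-time estimates} freely, in particular for the difference of two solutions. They also show that the asymptotics in Hypothesis \ref{h:2} may be differentiated.

\textbf{Translates of the front.} For $\theta=(\sigma,\tau)$, with $\tau=0$ in case (S), put
\[
q^\theta(x,t)=q(x-\sigma,t-\tau),\qquad A=A(\theta)=e^{(\eta-ik_*)\sigma-i\omega_*\tau},
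\]
and define $u_-^\theta$ like $q^\theta$. The tail of $q^\theta$ is given by \eqref{e:tail} with $a,b$ replaced by $A(a-b\sigma),Ab$. The leading tail coefficients of $q_x$ and $q_t$ are $(ik_*-\eta)b_p$ and $i\omega_*b_p$. In case (P) they are linearly independent over $\R$. So $\theta\mapsto q^\theta(\cdot,t)$ is a smooth immersion, and for $\theta'$ within a fixed small distance of $\theta$,
\begin{equation}\label{e:imm}
\|(q^\theta-q^{\theta'})(\cdot+\sigma,t)\|_\loc\asymp\|(q^\theta-q^{\theta'})(\cdot+\sigma,t)\|_{p+2}\asymp|\theta-\theta'| .
\end{equation}

\section{Linear estimates}\label{s:lin}

\subsection{The critical mode in the leading edge}

Write $\cS=S(\partial_x)$ and $D=-i\partial_x$. Let $\psi,\tilde\psi$ be smooth even cutoffs with small supports, with $\psi=1$ near $0$ and $\tilde\psi=1$ on the support of $\psi$. We extract the envelope of the critical mode from a real function $V$, and reinsert it, by
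\[
\cE V=\mathfrak n\,\psi(D)\ee^*(D)[e^{-ik_*x}V],\qquad \cI Z=\Re[e^{ik_*x}\tilde\psi(D)\ee(D)Z].
\]
Here $\mathfrak n=1$ in case (S), where envelopes are real, and $\mathfrak n=2$ in case (P). Up to the factors $e^{\pm ik_*x}$, both maps are convolutions with Schwartz functions. In case (P), $\cE$ annihilates the complex conjugate mode: it has disjoint Fourier support if $k_*\neq0$, and belongs to another eigenvalue if $k_*=0$. Thus $\cE\cI=\psi(D)$.

Let $G_r$ be the kernel of $\tilde\psi(D)e^{r\Lambda(D)}$, and let $P^\mathrm s=1-\cI\cE$. For integers $r\ge0$ we have $\cE e^{r\cS}=G_r*\cE$. By Hypothesis \ref{h:1}, the symbol of $e^{r\cS}P^\mathrm s$ is a Schwartz function for $r\geq1$, with seminorms $O(e^{-cr})$. Hence
\begin{equation}\label{e:Ps}
\|\jb x^{-N}e^{r\cS}P^\mathrm sV\|_{L^\infty}\le C_Ne^{-cr}\|\jb x^{-N}V\|_{L^\infty},\qquad r=0,1,2,\dots
\end{equation}

Let $H_r(x)=(4\pi\alpha r)^{-1/2}e^{-x^2/(4\alpha r)}$. Rescaling $\ell$ by $\sqrt r$ in the Fourier integral gives, for $r\geq1$ and all $k,N$,
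\begin{equation}\label{e:G}
\begin{gathered}
|\partial^kG_r(x)|+r^{1/2}|\partial^k(G_r-H_r)(x)|\le C_{k,N}\,r^{-(k+1)/2}\jb{x/\sqrt r}^{-N},\\
\|\partial^k(G_{r+1}-G_r)\|_{L^\infty}\le C_kr^{-(k+3)/2}.
\end{gathered}
\end{equation}
In the expansion of $\partial^kG_r(0)$ by Laplace's method, parity leaves only odd powers of $r^{-1/2}$. Taylor expansion of $G_r'$ to third order then gives, for a constant $y_*$ and $\gamma_*=(4\sqrt\pi\,\alpha^{3/2})^{-1}$,
\begin{equation}\label{e:G1}
G_r'(-y)=\gamma_*(r+1)^{-3/2}(y+y_*)+O\big(\jb r^{-3/2}\jb y\min\{1,\jb y^2/\jb r\}\big),\qquad r\ge0 .
\end{equation}

We define the reflection about $\sigma$ by $(\cR_\sigma Z)(x)=Z(\sigma+x)+(-1)^pZ(\sigma-x)$.

\begin{lemma}\label{l:refl}
For $k\in\{p,p+2\}$ and $r\ge0$,
\[
\|\partial^k\cR_\sigma G_r*h\|_{L^\infty}\le C\jb r^{-(3+k-p)/2}\int\jb{y-\sigma}^{2-p}|h|\,dy+C(1-p)\jb r^{-(k+1)/2}\Big|\int h\,dy\Big| .
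\]
\end{lemma}
\begin{proof}
Take $\sigma=0$. The kernel is $\Gamma(x,y)=G_r(x-y)+(-1)^pG_r(-x-y)$. Since $H_r$ is even, $\partial_y^{1-p}\Gamma(x,0)$ involves only $G_r-H_r$. So \eqref{e:G} bounds both $\partial_x^k\partial_y^{1-p}\Gamma(x,0)$ and $\partial_x^k\partial_y^{2-p}\Gamma(x,y)$ by $C\jb r^{-(3+k-p)/2}$. Now expand in $y$ with a remainder of order $2-p$.
\end{proof}

\subsection{Decay modulo symmetries}

Let $\cM_\tau$ be the time-one map of the linearization at $q^{(0,\tau)}$. Let $\cN_\tau$ be the span of $q_x(\cdot,-\tau)$ and $q_t(\cdot,-\tau)$. We omit the subscript when $\tau=0$, and we complexify all spaces in the proofs of this subsection. The time-one maps of the linearizations at $u_-$ and at $0$ are denoted by $\cM_-$ and $\cM_+=e^{-\eta x}e^{\cS}e^{\eta x}$.

\begin{lemma}\label{l:left}
The spectral radius of $\cM_-$ on $e^{-\kappa x}L^\infty$ is less than one.
\end{lemma}
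\begin{proof}
Under (W1) this follows by Fourier transform. Under (W2), the weight replaces $\ell$ by $\ell+i\kappa$, and the change of frame contributes the growth rate $\kappa c_\mathrm{ph}$. For small $\ell$ and $\kappa$,
\[
\Re\lambda_-(\ell+i\kappa)+\kappa c_\mathrm{ph}\le-\tfrac12d_-\ell^2+\kappa c_\mathrm g+C\kappa^2<0 .
\]
The remaining Bloch spectrum stays in a fixed left half plane. So solutions decay exponentially in $e^{-\kappa x}L^2$ for every small $\kappa>0$. Apply this, with two neighboring values of $\kappa$, to the restrictions of the data to unit intervals. Smoothing and summation over the intervals give decay in $e^{-\kappa x}L^\infty$.
\end{proof}

Fix $\vartheta_0\in(\pi/2,\pi-|\arg\alpha|)$. For small $\delta_0>0$ put
\[
\Omega_0=\{e^\lambda:0<|\lambda|\le\delta_0,\ |\arg\lambda|\le\vartheta_0\},\qquad \Omega=\Omega_0\cup\{|z|\ge1,\ z\ne1\}.
\]
The set $\Omega$ is connected. By Hypothesis \ref{h:1} and Lemma \ref{l:left}, it misses the spectra of $\cM_-$ and of all the matrices $e^{S(ik)}$, $k\in\R$.

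\begin{lemma}\label{l:fred}
For $z\in\Omega$, the operator $\cM-z$ is Fredholm of index zero on $X_{p+1}$. If $\mu>0$ is small, then
\begin{equation}\label{e:closed}
\dist_\loc(w,\cN)\le C\|(\cM-1)w\|_\loc\qquad\text{for all }w\in X_\loc .
\end{equation}
\end{lemma}
\begin{proof}
Let $X$ be either space. Let $X^\pm$ be the spaces on $\R$ defined by the formulas for its weight on $\pm x\ge0$. Choose a smooth partition of unity $\chi_-+\chi_+=1$ adapted to the two half lines, and cutoffs $\tilde\chi_\pm$ of the same kind that equal one on the supports of $\chi_\pm$.

The operators $\tilde\chi_\pm\cM-\cM_\pm\tilde\chi_\pm\colon X\to X^\pm$ are compact. Indeed, by Duhamel's formula they solve the limiting equation with a forcing that is exponentially localized relative to the weight, and the Arzel\`a--Ascoli theorem applies. If both $\cM_\pm-z$ are invertible on $X^\pm$, then $\sum_\pm\chi_\pm(\cM_\pm-z)^{-1}\tilde\chi_\pm$ is a left inverse of $\cM-z$ modulo compact operators. So $\cM-z$ has closed range and a finite-dimensional kernel.

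For $X=X_{p+1}$ and $z\in\Omega$, the operator $\cM_+-z$ is invertible because $(e^{S(ik)}-z)^{-1}+z^{-1}$ is a Schwartz function of $k$. The index of a semi-Fredholm operator is locally constant, and it is zero for large $z$. This proves the first claim.

For $X=X_\loc$ and $z=1$, the same argument applies since $\Lambda(\ell\pm i\mu)$ is small and nonzero for small real $\ell$ and small $\mu>0$. The kernels are finite-dimensional and decrease with $\mu$, so they are independent of small $\mu$. By Hypothesis \ref{h:4} they then equal $\cN$. Closedness of the range gives \eqref{e:closed}.
\end{proof}

\begin{prop}\label{p:lin}
For all $\tau$, all $n\ge1$ and all $g\in X_{p+1}$,
\[
\dist_\loc(\cM_\tau^ng,\cN_\tau)\le Cn^{-1/2}\|g\|_{p+1}.
\]
\end{prop}
\begin{proof}
The linearized evolution over times at most one is bounded on both spaces and maps the spaces $\cN_\tau$ into each other. So it suffices to treat $\tau=0$. We claim that if $\delta_0$ is small, $z=e^\lambda\in\Omega_0$, and $(z-\cM)w=g$ in $X_{p+1}$, then
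\begin{equation}\label{e:res}
\|w\|_\loc\le C|\lambda|^{-3/2}\|g\|_{p+1}.
\end{equation}
By \eqref{e:closed} there is $\varphi\in\cN$ with
\begin{equation}\label{e:wphi}
\|w-\varphi\|_\loc\le C(\|g\|_{p+1}+|\lambda|\,\|w\|_\loc).
\end{equation}
Put $\cB w=e^{\eta x}(\cM-\cM_+)w$. Since $f'(q)-f'(0)$ is bounded, and is $O(xe^{-\eta x})$ at $+\infty$, we have $|\cB w|\le C\|w\|_\loc e^{-c|x|}$. Moreover,
\[
(z-e^\cS)(e^{\eta x}w)=e^{\eta x}g+\cB w,\qquad(1-e^\cS)(e^{\eta x}\varphi)=\cB\varphi .
\]
By the choice of $\vartheta_0$, the equation $\Lambda(\ell)=\lambda$ has a root with $-\Im\ell\asymp|\ell|\asymp|\lambda|^{1/2}$. The functional $[W]=\int\ee^*(\ell)W(x)e^{-i(k_*+\ell)x}dx$ satisfies $[e^\cS W]=z[W]$. Applying it to both identities gives
\[
(z-1)[e^{\eta x}\varphi]=[e^{\eta x}g]+[\cB(w-\varphi)].
\]
At $+\infty$ the leading term of $e^{\eta x}\varphi$ is $x^p(\varphi_+e^{ik_*x}\ee_0+\varphi_-e^{-ik_*x}\bar\ee_0)$, with $\varphi_-=0$ in case (S). As noted before \eqref{e:imm}, the coefficients determine $\varphi$, so $|\varphi_+|+|\varphi_-|\asymp\|\varphi\|_\loc$. Integration gives
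\[
[e^{\eta x}\varphi]=\varphi_+(i\ell)^{-p-1}+O(|\ell|^{-p}\|\varphi\|_\loc).
\]
Here the term with $\varphi_-$ is an error, because it oscillates if $k_*\ne0$, and because $\ee^*(\ell)\bar\ee_0=O(\ell)$ if $k_*=0$. Therefore
\[
|\lambda|^{(1-p)/2}|\varphi_+|\le C\big(|\lambda|^{-(p+2)/2}\|g\|_{p+1}+\|w-\varphi\|_\loc+|\lambda|^{1-p/2}\|\varphi\|_\loc\big).
\]
The conjugate branch gives the same bound for $\varphi_-$. With \eqref{e:wphi} we obtain
\[
\|w\|_\loc\le C|\lambda|^{-3/2}\|g\|_{p+1}+C|\lambda|^{1/2}\|w\|_\loc ,
\]
which proves \eqref{e:res}.

By \eqref{e:res} and Hypothesis \ref{h:4}, $\cM-z$ is injective on $X_{p+1}$ for $z\in\Omega$. By Lemma \ref{l:fred} it is invertible. For large $n$ we may thus enclose the spectrum by a contour made of three parts: the arc $|\lambda|=1/n$, $|\arg\lambda|\le\vartheta_0$, the two edges of $\Omega_0$, and a fixed curve in the open unit disk. Then
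\[
\|(\cM-1)\cM^ng\|_\loc=\frac1{2\pi}\Big\|\oint(z-1)z^n(z-\cM)^{-1}g\,dz\Big\|_\loc\le Cn^{-1/2}\|g\|_{p+1},
\]
and \eqref{e:closed} completes the proof.
\end{proof}

\section{The leading edge}\label{s:edge}

From now on $u$ is the solution in Theorem \ref{t:main}. We write $\chi_L=\chi(\cdot/L)$, $T=L^2$ and $t_j=j+T$. The heat flow predicts the amplitude $\cA(t/T)$ for the front, where
\[
\cA(s)=2\int_0^\infty H_s(r)\,\partial_r^p(r^p\chi(r))\,dr=\frac{1}{2^p\sqrt\pi\,(\alpha s)^{p+1/2}}\int_0^\infty r^{2p}\chi(r)e^{-r^2/(4\alpha s)}\,dr .
\]
This function is continuous with $\cA(0)=1$. By admissibility it never vanishes, and $s^{p+1/2}\cA(s)$ has a nonzero limit at infinity.

Given parameters $\theta_i=(\sigma_i,\tau_i)$ with $\theta_0=\theta_1=0$, put $A_i=A(\theta_i)$ and $w_i=(u-q^{\theta_i})(\cdot+\sigma_i,i)$. We say that $B(j,K)$ holds if, for $0\le i\le j$ and with $\theta_{-1}=0$,
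\begin{equation}\label{e:B}
\|w_i\|_{p+2}\le\frac K{t_i},\qquad|\theta_i-\theta_{i-1}|\le\frac K{t_i},\qquad\frac13\le\Big|\frac{A_i}{\cA(i/T)}\Big|\le3 .
\end{equation}
Since $|A_i|=e^{\eta\sigma_i}$, the last condition gives, with constants independent of $K$,
\begin{equation}\label{e:Asize}
|A_i|\asymp(1+i/T)^{-p-1/2},\qquad|\sigma_i|\le C\log(2+i/T),\qquad|\sigma_i-\sigma_j|\le C\ \text{ if }t_i\ge t_j/2 .
\end{equation}
By \eqref{e:data} and $|\chi(r)-1|\le Cr^2$, we also have $\|w_0\|_{p+2}\le C/T$.

\begin{prop}\label{p:edge}
Let $L$ be large and $1\le K\le L$. Then $B(j,K)$ implies
\begin{equation}\label{e:edge}
|w_j(x)|\le\frac C{t_j}\big(K\rho_{p+1}(x)+\rho_{p+2}(x)\big),\qquad|A_j-\cA(j/T)|\le\frac{CK}{L}|A_j| .
\end{equation}
\end{prop}

The point of the first bound is that $K$ no longer multiplies the fastest growing term. For the rest of this section we assume $B(j,K)$ and write $t=t_j$.

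\subsection{An exact representation}

Let $V_i=e^{\eta x}u(\cdot,i)$, $Q^\theta=e^{\eta x}q^\theta(\cdot,0)$ and $f_2(u)=f(u)-f'(0)u$. Duhamel's formula over one period reads
\[
V_{i+1}=e^\cS V_i+F_i,\qquad Q^\theta=e^\cS Q^\theta+F^\theta,\qquad F_i=\int_0^1e^{(1-s)\cS}\big[e^{\eta x}f_2(u(i+s))\big]ds,
\]
where $F^\theta$ is the same integral with $q^\theta$ in place of $u$. Since $|f_2'(u)|\le C\min\{1,|u|\}$ and $\kappa<\eta$, the sources are localized on both sides of the interface:
\begin{equation}\label{e:F}
|F^\theta|+|\partial_\theta F^\theta|\le C|A|e^{-c|x-\sigma|},\qquad|F_i-F^{\theta_i}|\le CKt_i^{-1}|A_i|e^{-c|x-\sigma_i|}.
\end{equation}
Denote the images of $V_i,Q^\theta,F_i,F^\theta$ under $\cE$ by $Z_i,Z^\theta,h_i,h^\theta$. Then
\[
Z_j=G_j*Z_0+\sum_{0\le i<j}G_{j-1-i}*h_i,\qquad h^\theta=Z^\theta-G_1*Z^\theta .
\]
The functions $h_i,h^\theta$ satisfy \eqref{e:F} with any negative power in place of the exponential. By \eqref{e:tail}, $Z^\theta$ is a smooth function with
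\begin{equation}\label{e:Ztheta}
Z^\theta(\sigma+x)=A\big[(a+bx)1_{x>0}+O(\jb x^{-N})\big]\qquad\text{for all }N,
\end{equation}
and this may be differentiated for $x\ne0$. The symbol $1-e^{\Lambda(\ell)}=\alpha\ell^2+O(\ell^3)$ vanishes to second order. So the remainder in \eqref{e:Ztheta} does not contribute to the first two moments of $h^\theta$, and
\begin{equation}\label{e:mom}
\int h^\theta dx=-\alpha bA,\qquad\int(x-\sigma)h^\theta dx=\beta_0A,
\end{equation}
with a constant $\beta_0$ independent of $\theta$. In particular, $|\int h_i|\le CK|A_i|/t_i$ if $p=0$.

Write $\cR=\cR_{\sigma_j}$. The function $\partial^pZ^\theta-b_pA1_{x>0}$ is integrable, and $\int_{-\infty}^xG_n\to\frac12$ locally uniformly. Hence $\cR G_n*Z^\theta\to b_pAx^p$ as $n\to\infty$. Telescoping gives
\begin{equation}\label{e:frozen}
\cR G_n*Z^\theta=b_pAx^p+\sum_{r\ge n}\cR G_r*h^\theta,\qquad n\ge0 .
\end{equation}
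The series converges by Lemma \ref{l:refl} and \eqref{e:mom}.

We now separate the initial data and the old sources from the recent ones. Here $Z^0$ and $h^0$ refer to $\theta=0$.
\begin{itemize}
\item If $j\le T$, put $Y_j=\frac12b_px^p+G_j*(Z_0-Z^0)$. Let $\tilde h_i=h_i$ for $i\ge0$ and $\tilde h_i=h^0$ for $i<0$.
\item If $j>T$, put $Y_j=G_j*Z_0+\sum_{0\le i<j/2}G_{j-1-i}*h_i$. Let $\tilde h_i=h_i$ for $i\ge j/2$ and $\tilde h_i=0$ for $i<j/2$.
\end{itemize}
In both cases, with $g_r=\tilde h_{j-1-r}-h^{\theta_j}$, identity \eqref{e:frozen} yields
\begin{equation}\label{e:dec}
\cR(Z_j-Z^{\theta_j})=\cR Y_j-b_pA_jx^p+\sum_{r\ge0}\cR G_r*g_r .
\end{equation}
From \eqref{e:B}, \eqref{e:Asize} and \eqref{e:F} we obtain
\begin{equation}\label{e:g}
\int\jb{y-\sigma_j}^3|g_r|\,dy\le CK|A_j|\frac{\min\{r+1,t\}}t .
\end{equation}
If $p=0$, then in addition $|\int g_r|\le CK|A_j|/t$ for $r<j$, and $\int g_r=0$ for $r\ge j$.

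\subsection{Initial data and old sources}

\begin{lemma}\label{l:old}
We have
\begin{gather}
\|\partial^kY_j\|_{L^\infty}\le C|A_j|t^{(p-k)/2},\qquad k=p+1,\ p+2,\label{e:Y1}\\
|2\partial^pY_j(0)-b_p\cA(j/T)|\le CK|A_j|/L .\label{e:Y2}
\end{gather}
If $p=1$ and $j>T$, then also $|\int Y_j|\le Cj|A_j|$.
\end{lemma}
\begin{proof}
\emph{The case $j\le T$.} Here $|A_j|\asymp1$ and $t\asymp L^2$. Put $z=b_p(\chi_L-1)x^p$, so that $\|\partial^kz\|_\infty\le CL^{p-k}$ for $k\ge p$. Insert \eqref{e:tail} into $\cE[(\chi_L-1)Q^0]$ and expand the symbol of $\cE$ at zero. The exponentially small term in \eqref{e:tail} contributes $O(L^{-N})$, since $\chi-1$ is flat at $0$. So does the conjugate mode if $k_*\ne0$, while for $k_*=0$ it gains one derivative in case (P). Including the perturbation allowed in \eqref{e:data}, we find
\[
Z_0-Z^0=z+\tilde z,\qquad\|\partial^k\tilde z\|_\infty\le C(L^{p-k-1}+L^{-2})\quad\text{for }k\ge p .
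\]
Since $\|G_j\|_{L^1}\le C$, this gives \eqref{e:Y1}. The measure $G_j-H_j$ has mean zero and a bounded first absolute moment, where $H_0$ is the Dirac mass. Hence
\[
2\partial^pY_j(0)=b_p+2H_j*\partial^pz(0)+O(L^{-1})=b_p\cA(j/T)+O(L^{-1}).
\]

\emph{The case $j>T$.} Here $|A_j|\asymp L^{2p+1}j^{-p-1/2}$ and $t\asymp j$. The commutator $\cE[\chi_LQ^0]-\chi_LZ^0$ is $O(L^{-1}\jb x^p\jb{x/L}^{-N})$. With \eqref{e:Ztheta} and \eqref{e:data} this gives
\[
Z_0=z_0+\tilde z_0,\qquad z_0=b_p\chi_Lx^p1_{x>0},\qquad\|\jb x^p\tilde z_0\|_{L^1}\le CL^{2p},\qquad\|\jb x^pZ_0\|_{L^1}\le CL^{2p+1}.
\]
All sums below run over $0\le i<j/2$.

Let $p=0$. Expanding the kernel about $\sigma_i$ for each source gives
\[
\|\partial^kY_j\|_\infty\le Cj^{-(k+1)/2}\Big(L+\sum\Big|\int h_i\Big|\Big)+Cj^{-(k+2)/2}\sum|A_i| .
\]
Since $\sum|\int h_i|\le CK\le CL$ and $\sum|A_i|\le CL\sqrt j$, we obtain \eqref{e:Y1}.

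Let $p=1$, and put $M=\int Y_j=\int Z_0+\sum\int h_i$. Move all sources to the origin and to time zero. By \eqref{e:G}, for $0\le k\le3$,
\[
\|\partial^k(Y_j-MG_j)\|_\infty\le Cj^{-(k+2)/2}\Big(L^3+\sum|A_i|\Big(\jb{\sigma_i}+\frac{i+1}{\sqrt j}\Big)\Big)\le C|A_j|j^{(1-k)/2}.
\]
To bound $M$ we evaluate at the interface. By \eqref{e:B}, $|Z_j(\sigma_j)|\le C|A_j|$. The sources with $i\ge j/2$ contribute at most $C|A_j|\sqrt j$ to $Z_j(\sigma_j)$. Hence $|Y_j(\sigma_j)|\le C|A_j|\sqrt j$. As $|\sigma_j|\le C\log(2j/T)$, we have $|G_j(\sigma_j)|\ge cj^{-1/2}$. The case $k=0$ of the last display now gives $|M|\le Cj|A_j|$, and \eqref{e:Y1} follows.

It remains to prove \eqref{e:Y2}. By Lemma \ref{l:refl} with $\sigma=0$, the sources contribute to $2\partial^pY_j(0)$ at most
\[
Cj^{-3/2}\sum|A_i|\jb{\sigma_i}^{2-p}+C(1-p)Kj^{-1/2}\le CK|A_j|/L .
\]
Indeed, the sum is $O(L^2)$ for $p=1$ and $O(L\sqrt j\log^2(2j/T))$ for $p=0$. Since $|\partial^pG_j(y)|\le Cj^{-p-1/2}\jb y^p$, the term $\tilde z_0$ contributes $O(|A_j|/L)$. Replacing $G_j$ by $H_j$ in the term with $z_0$ costs $Cj^{-(p+2)/2}L^{p+1}\le C|A_j|/L$. Finally, $2\partial^pH_j*z_0(0)=b_p\cA(j/T)$.
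\end{proof}

\subsection{Proof of Proposition \ref{p:edge}}

By Lemma \ref{l:refl} and \eqref{e:g}, the functions $\gamma_r=\cR G_r*g_r$ satisfy
\[
\|\partial^p\gamma_r\|_\infty+\jb r\|\partial^{p+2}\gamma_r\|_\infty\le CK|A_j|t^{-1}\jb r^{-1/2},\qquad\sum_r\|\partial^p\gamma_r\|_\infty\le CK|A_j|t^{-1/2}.
\]
Each $\gamma_r$ has the parity of $x^p$. So
\[
|\gamma_r(x)-x^p\partial^p\gamma_r(0)|\le CK|A_j|t^{-1}\jb r^{-1/2}|x|^p\min\{1,x^2/\jb r\}.
\]
We sum over $r$, and expand $\cR Y_j$ using \eqref{e:Y1}. Then \eqref{e:dec} becomes
\begin{gather}
\cR(Z_j-Z^{\theta_j})(x)=\mathfrak c\,x^p+O\big(|A_j|t^{-1}(K\jb x^{p+1}+\jb x^{p+2})\big),\label{e:exp}\\
\mathfrak c=2\partial^pY_j(\sigma_j)-b_pA_j+2\sum_{r\ge0}\partial^pG_r*g_r(\sigma_j).\label{e:c}
\end{gather}
By \eqref{e:B}, $|(Z_j-Z^{\theta_j})(\sigma_j+x)|\le CK|A_j|/t$ for all $x\le1$. Taking $x=1$ in \eqref{e:exp} gives
\begin{equation}\label{e:csmall}
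|\mathfrak c|\le CK|A_j|/t .
\end{equation}
With \eqref{e:c} and \eqref{e:Y1}, this implies
\begin{equation}\label{e:Aj}
b_pA_j=2\partial^pY_j(0)+O\big(|A_j|(K+|\sigma_j|)t^{-1/2}\big).
\end{equation}
Since $|\sigma_j|t^{-1/2}\le C/L$, the second bound in \eqref{e:edge} follows from \eqref{e:Y2}.

The bound for $x\le1$ also allows us to remove the reflection in \eqref{e:exp}. Thus
\begin{equation}\label{e:Zbound}
|(Z_j-Z^{\theta_j})(\sigma_j+x)|\le C|A_j|t^{-1}(K\jb x^{p+1}+\jb x^{p+2}),\qquad x\in\R .
\end{equation}
The same bound holds after applying $\cI$. The remaining part of $V_j-Q^{\theta_j}$ is
\[
P^\mathrm s(V_j-Q^{\theta_j})=e^{j\cS}P^\mathrm s(V_0-Q^{\theta_j})+\sum_{r<j}e^{r\cS}P^\mathrm s(F_{j-1-r}-F^{\theta_j}).
\]
We have $t/t_{j-1-r}\le r+2$. So \eqref{e:B}, \eqref{e:F} and $\|w_0\|_{p+2}\le C/T$ give
\begin{gather*}
\|F_{j-1-r}-F^{\theta_j}\|_\infty\le C\jb r^CK|A_j|t^{-1},\\
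|(V_0-Q^{\theta_j})(\sigma_j+x)|\le C\jb j^C|A_j|t^{-1}(K\jb x^p+\jb x^{p+2}).
\end{gather*}
By \eqref{e:Ps}, this part also satisfies \eqref{e:Zbound}. Since $(V_j-Q^{\theta_j})(\sigma_j+x)=|A_j|e^{\eta x}w_j(x)$, we have proved the first bound in \eqref{e:edge} for $x\ge0$. For $x\le0$ it is part of \eqref{e:B}.\qed

\section{The wake}\label{s:wake}

This section concerns only (W2). The weight $e^{-\kappa x}$ gives no useful control far behind the interface. The following substitute will suffice.

\begin{prop}\label{p:wake}
Let $K\ge1$ and $\eps>0$. If $L$ is large enough, then $B(j,K)$ implies
\[
\|w_j\|_{L^\infty}\le C,\qquad\|w_j-w_j(\cdot+1)\|_{L^\infty}\le\eps .
\]
If $B(j,K)$ holds for all $j$, and $\theta(t)$ interpolates the $\theta_j$ linearly, then $|u|\le\|q\|_\infty+2\|\Phi\|_\infty+1$ and Theorem \ref{t:main}(iv) holds.
\end{prop}

\subsection{Modulated wave trains}

We work in the frame moving with speed $c_\mathrm{ph}$, put $\cP_-(\nu)=\cP_*(\nu)+c_\mathrm{ph}\nu$, and write $\|\cdot\|$ for the $L^2$ norm. Since $0$ is an algebraically simple eigenvalue of $\cL_0$, the implicit function theorem gives wave trains of wavelength $1+s$ for small $s$. Their $1$-periodic profiles $\Phi(y;s)$ and speeds $\sfc(s)$ are smooth, with $\Phi(\cdot;0)=\Phi$ and $\sfc(0)=0$, and solve
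\begin{equation}\label{e:wt}
\cP_-(\nabla)\Phi+\sfc(s)\nabla\Phi+f(\Phi)=0,\qquad\nabla=(1+s)^{-1}\partial_y .
\end{equation}
Differentiating at $s=0$ shows that $(\cL_\ell-i\sfc'(0)\ell)(-\Phi_y+i\ell\Phi_s)=O(\ell^2)$. Hence $\lambda_-(\ell)=i\sfc'(0)\ell+O(\ell^2)$, and the spectral projection of $-\Phi_y+i\ell\Phi_s$ is an eigenfunction $\varphi_\ell=-\Phi_y+i\ell\Phi_s+O(\ell^2)$.

Fix a small $\ell_0>0$ and let $\Pi$ be the Fourier projection onto $|\ell|\le\ell_0$. All Sobolev norms are equivalent on $\Pi L^2$. For $\xi\in\Pi L^2$ define
\[
\cJ\xi=\frac1{2\pi}\int e^{i\ell y}\varphi_\ell(y)\hat\xi(\ell)\,d\ell=-\Phi_y\xi+\Phi_s\xi_y+\cK\xi_{yy}.
\]
By the Bloch transform, $\cK\colon\Pi L^2\to H^k$ is bounded for every $k$. The spectral projection of $\cL_-$ onto these modes has the form $\cJ\cC$ with $\cC\colon L^2\to\Pi L^2$ bounded. All these operators preserve real functions, and
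\begin{equation}\label{e:bloch}
\cL_-\cJ=\cJ\lambda_-(D),\qquad\|e^{t\cL_-}(1-\cJ\cC)\|_{H^m\to H^m}\le Ce^{-ct}.
\end{equation}

A \emph{representation} of a function $\tilde u$ is a pair $(X,v)$, with $X\colon\R\to\R$, such that
\[
\tilde u\circ X=\Phi(\cdot;s)+\cK s_y+v,\qquad s=X_y-1\in\Pi L^2\text{ small},\qquad v\in H^m .
\]
With a constant $C_*\geq1$ to be chosen, its energy and dissipation are
\[
E=\|s\|^2+C_*\|v\|_{H^m}^2,\qquad\cD=\|s_y\|+\|v\|_{H^m}.
\]
Note that $\cD=0$ on every wave train of the family \eqref{e:wt}.

\subsection{An energy inequality}

\begin{lemma}\label{l:energy}
There are an integer $n_1$ and constants $C_*,\eps_1>0$ with the following property. Let $\tilde u$ be a bounded solution on $[0,n_1]$ of
\begin{equation}\label{e:forced}
\tilde u_t=\cP_-(\partial_x)\tilde u+f(\tilde u)+\beta(t)1_{x>x_0(t)}\tilde u_x+g,
\end{equation}
where $|\beta(t)|+\|g(t)\|\le\delta\le\eps_1$ and $|\dot x_0|\le|c_\mathrm{ph}|+1$. Suppose that $\tilde u(0)$ has a representation with $E(0)\le\eps_1^2$. Then each $\tilde u(t)$ has a representation, and
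\[
\|s(t)-s(0)\|+\cD(t)\le C(\cD(0)+\delta),\qquad E(n_1)\le E(0)-c\,\cD(0)^2+C\delta^{4/3}.
\]
\end{lemma}
\begin{proof}
Choose $n_1$ so that the norm in \eqref{e:bloch} is at most $\frac12$ at $t=n_1$. A subscript $0$ denotes initial values. Put $\sfc_2(s)=\sfc(s)-\sfc'(0)s$ and $\tilde\lambda(\ell)=\lambda_-(\ell)/(i\ell)$. Fix a step function from $0$ to $1$ whose derivative is a Schwartz function in $\Pi L^2$. Let $\sfH$ be its translate centered at $X_0^{-1}(x_0(0))$.

\emph{Step 1: the coordinates.} We define $X$ by
\[
X_t=\gamma-\beta\sfH,\qquad\gamma=\tilde\lambda(D)s+\Pi\sfc_2(s_0)+\zeta,\qquad\zeta=n_1^{-1}e^{t\lambda_-(D)}\cC v_0 .
\]
Then $s$ solves a linear ODE in $\Pi L^2$,
\begin{equation}\label{e:s}
s_t=\lambda_-(D)s+\Pi\partial_y\sfc_2(s_0)+\zeta_y-\beta\sfH' .
\end{equation}
Since $\|\partial_y\sfc_2(s_0)\|\le C\eps_1\cD_0$, we obtain
\begin{equation}\label{e:sbound}
\|s-e^{t\lambda_-(D)}s_0\|\le C(\|v_0\|+\eps_1\cD_0+\delta),\qquad\|s-s_0\|+\|s_y\|\le C(\cD_0+\delta).
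\end{equation}

\emph{Step 2: the remainder.} Put $U=\tilde u\circ X=\Phi(\cdot;s)+\cK s_y+v$ and $\nabla=X_y^{-1}\partial_y$. Then
\begin{equation}\label{e:v}
v_t=\big[\cP_-(\nabla)U+\sfc(s)\nabla U+f(U)\big]+(\gamma-\sfc(s))\nabla U-\Phi_s(\cdot;s)\gamma_y-\cK\gamma_{yy}+N_1,
\end{equation}
where
\[
N_1=g\circ X+\beta\big((1_{X>x_0}-\sfH)\nabla U+\Phi_s(\cdot;s)\sfH'+\cK\sfH''\big).
\]
The difference of the two steps is bounded in $L^2\cap L^\infty$. Hence $\|N_1\|\le C\delta(1+\|v\|_{H^1})$.

By \eqref{e:wt}, the bracket in \eqref{e:v} vanishes if $s$ is constant and $v=0$. So each of its terms contains a factor $\partial_y^ks$ with $k\geq1$, or a factor $\partial_y^k(\cK s_y+v)$ with $0\le k\le2m$. Next,
\[
\gamma-\sfc(s)=(\tilde\lambda(D)-\sfc'(0))s+\zeta+\big(\Pi\sfc_2(s_0)-\sfc_2(s)\big).
\]
The first two terms here are $O(\cD_0+\delta)$ in $L^2$, because $\tilde\lambda(0)=\sfc'(0)$. The last is $O(\eps_1(\cD_0+\delta))$, by \eqref{e:sbound} and $\|(1-\Pi)\sfc_2(s_0)\|\le C\|\partial_y\sfc_2(s_0)\|$. Derivatives of $v$ enter \eqref{e:v} linearly. Therefore, as long as $\|v\|_{H^m}\le C\eps_1$, the right side of \eqref{e:v} equals its part that is linear in $(s,v,\zeta)$, plus a remainder $N$ with
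\[
\|N\|\le C\eps_1(\cD_0+\|v\|_{H^{2m}})+C\delta .
\]

To compute the linear part we may assume by density that $s=\xi_y$ with $\xi\in\Pi L^2$. The expression $\cP_-(\nabla)U+f(U)$ equals $(\cP_-(\partial_x)\tilde u+f(\tilde u))\circ X$. Its linearization is thus
\[
\cL_-(\Phi_s\xi_y+\cK\xi_{yy}+v-\Phi_y\xi)=\cL_-(\cJ\xi+v).
\]
The terms containing $\gamma$ contribute $-\cJ(\lambda_-(D)\xi+\zeta)$. By \eqref{e:bloch},
\[
v_t=\cL_-v-\cJ\zeta+N .
\]
We solve this equation by contraction in $C([0,n_1];H^m)\cap L^2(0,n_1;H^{2m})$, using maximal regularity in $L^2$. The solution has norm at most $C(\cD_0+\delta)$. It represents $\tilde u$, since bounded solutions of \eqref{e:forced} are unique. By the choice of $\zeta$, the solution for $N=0$ equals $e^{n_1\cL_-}(1-\cJ\cC)v_0$ at time $n_1$. Hence
\begin{equation}\label{e:vend}
\|v(n_1)\|_{H^m}^2\le\tfrac12\|v_0\|_{H^m}^2+C\eps_1^2\cD_0^2+C\delta^2 .
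\end{equation}

\emph{Step 3: the wavelength.} Take the $L^2$ product of \eqref{e:s} with $s$. The linear term is at most $-c\|s_y\|^2$. For the nonlinear term we use the cancellation $\int s_0\,\partial_y\sfc_2(s_0)\,dy=0$, which gives
\[
|\langle s,\partial_y\sfc_2(s_0)\rangle|=|\langle s-s_0,\partial_y\sfc_2(s_0)\rangle|\le C\eps_1\cD_0(\cD_0+\delta).
\]
The other two terms satisfy
\[
|\langle s,\zeta_y\rangle|\le C\|s_y\|\|v_0\|,\qquad|\beta\langle s,\sfH'\rangle|\le C\delta\|s\|_{L^\infty}\le C\delta\|s_y\|^{1/2}.
\]
By \eqref{e:sbound} we also have $\|\partial_ys_0\|\le C(\|s_y\|+\|v_0\|+\eps_1\cD_0+\delta)$. Young's inequality and integration in time yield
\[
\|s(n_1)\|^2\le\|s_0\|^2-c\|\partial_ys_0\|^2+C\|v_0\|^2+C\eps_1\cD_0^2+C\delta^{4/3}.
\]
Add $C_*$ times \eqref{e:vend}. Choosing first $C_*$ large and then $\eps_1$ small proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{p:wake}}

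For $j=0$ the claim follows from \eqref{e:data}. For $j\geq1$, interpolate the $\theta_i$ linearly and put
\[
w=u-q^{\theta(t)},\qquad\tilde u=u_-^{\theta(t)}+w .
\]
For $1\le t\le j$, the short-time estimates bound $w(\cdot+\sigma(t),t)$ and its derivative by $CK/(t+T)$ in $X_{p+2}$. The function $\tilde u$ solves \eqref{e:eq} with the forcing
\[
\big[f(q^\theta+w)-f(q^\theta)-f(u_-^\theta+w)+f(u_-^\theta)\big]+\dot\theta\cdot\partial_\theta(u_-^\theta-q^\theta).
\]
The bracket is at most $C|q^\theta-u_-^\theta||w|$. Since $\kappa<\eta_0$, it is $O(K/(t+T))$ in $L^2$. With $\beta=c_\mathrm{ph}\dot\tau-\dot\sigma$, the last term equals $\beta1_{x>\sigma}\partial_xu_-^\theta$ up to an error of the same size. The same is true if we replace $\partial_xu_-^\theta$ by $\tilde u_x$. Thus, in the frame of the wave train, $\tilde u$ solves \eqref{e:forced} with $\delta\le CK/(t+T)$.

Since $\theta_1=0$, \eqref{e:data} and smoothing give $\|w(1)\|_{H^m}\le C/T$. So $\tilde u(1)$ has a representation with $s=0$ and $E\le CT^{-2}$. Apply Lemma \ref{l:energy} on successive intervals of length $n_1$, setting the forcing to zero after time $j$. We obtain
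\[
\sup_tE(t)+\sum_k\cD(1+kn_1)^2\le CK^{4/3}T^{-1/3}.
\]
With $\vartheta(x,t)=X(\cdot,t)^{-1}(x-c_\mathrm{ph}t)$, the definition of a representation gives
\[
\|\tilde u-\Phi(\vartheta)\|_{L^\infty}+\|\vartheta_x-1\|_{L^\infty}\le C(\|s\|_{L^\infty}+\cD)\le CE^{1/2}.
\]
For large $L$, the function $\tilde u$ is therefore bounded by $\|\Phi\|_\infty+1$ and is $1$-periodic up to an error $\eps$. Since $u_-^\theta$ is exactly periodic, the first claim follows.

If $B(j,K)$ holds for all $j$, then $\cD(t)\to0$ and $\|s\|_{L^\infty}^2\le2\|s\|\|s_y\|\to0$. The remaining claims follow from $u=\tilde u+(q^\theta-u_-^\theta)$.\qed

\section{Stability argument --- proof of Theorem \ref{t:main}(i), (ii) and (iv)}\label{s:stab}

We first show that the linearization is accurate over any fixed number of periods.

\begin{lemma}\label{l:window}
Let $n,K\ge1$. If $L$ is large enough, then $B(i,K)$ implies
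\[
\|(u-q^{\theta_i})(\cdot+\sigma_i,i+n)-\cM_{\tau_i}^nw_i\|_{p+2}\le1/t_i .
\]
\end{lemma}
\begin{proof}
Put $\delta=K/t_i$ and let $\eps>0$. We claim that for large $L$ we can split $w_i=w^a+w^b$ with
\[
\|w^a\|_{p+2}\le\delta,\qquad\|w^a\|_{L^\infty}\le\eps,\qquad\|w^b\|_{p+2}\le C\eps\delta .
\]
Under (W1) we take $w^b=0$. Under (W2), define $x_1$ by $\delta e^{\kappa x_1}=1/\eps$ and put $w^b=w_i1_{x<-x_1}$. Since $|w_i|\le C$ by Proposition \ref{p:wake}, we have $\|w^b\|_{p+2}\le Ce^{-\kappa x_1}=C\eps\delta$. Choose an integer $R$ with $e^{-\kappa R}\le\eps^2/2$. For large $L$ and $-x_1\le x\le-R$, Proposition \ref{p:wake} gives
\[
|w_i(x)|\le|w_i(x+R)|+\eps/2\le\delta e^{\kappa(x_1-R)}+\eps/2\le\eps .
\]
For $x\ge-R$ we have $|w_i(x)|\le C_R\delta\le\eps$. This proves the claim.

Dropping $w^b$ changes both the nonlinear and the linearized solution at time $i+n$ by at most $C_n\eps\delta$ in $X_{p+2}$. The perturbation starting from $w^a$ stays below $C_n\eps$ in $L^\infty$ and below $C_n\delta$ in $X_{p+2}$. Its nonlinear terms therefore also contribute at most $C_n\eps\delta$. It remains to choose $\eps$ with $C_n\eps K\le1$.
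\end{proof}

\subsection{The induction}

We record a consequence of the short-time estimates and \eqref{e:imm}. Suppose that $\|w_j\|_{p+2}\le K/t_j$, that $\theta_{j+1}$ is close to $\theta_j$, and that $\|w_{j+1}\|_\loc\le K/t_{j+1}$. Then
\begin{equation}\label{e:C0}
|\theta_{j+1}-\theta_j|+\|w_{j+1}\|_{p+2}\le C_0K/t_{j+1},
\end{equation}
where $C_0\ge1$ does not depend on $K$ or $L$. We shall choose constants $R$, $n$, $K$ and $L$, in this order, and construct $\theta_j$ such that for all $j$,
\begin{equation}\label{e:ind}
B(j,C_0K)\text{ holds},\qquad\|w_j\|_{p+2}\le K/t_j .
\end{equation}

For $j\le n$ we put $\theta_j=0$. Then $\|w_j\|_{p+2}\le C_n/t_j$. So \eqref{e:ind} holds for $j\le n$ if $K\ge C_n$ and $L$ is large.

Assume \eqref{e:ind} up to some $j\ge n$, and put $i=j+1-n$. By Proposition \ref{p:edge}, we can write $w_i=w'+w''$ with $\|w'\|_{p+1}\le CK/t_i$ and $\|w''\|_{p+2}\le C/t_i$. Apply Proposition \ref{p:lin} to $w'$ and the short-time estimates to $w''$. With Lemma \ref{l:window}, we find $\varphi\in\cN_{\tau_i}$ such that $\|\varphi\|_\loc\le C_nK/t_i$ and
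\[
\|(u-q^{\theta_i})(\cdot+\sigma_i,j+1)-\varphi\|_\loc\le(CKn^{-1/2}+C_n)/t_i .
\]
We may take $\varphi$ real. Write $\varphi=\xi\cdot\partial_\theta q^{\theta_i}(\cdot+\sigma_i,0)$ and define $\theta_{j+1}=\theta_i+\xi$. The Taylor remainder is at most $C_nK^2/t_i^2$. For large $L$ we conclude that $\theta_{j+1}$ is close to $\theta_j$ and that
\begin{equation}\label{e:loc}
\|w_{j+1}\|_\loc\le(CKn^{-1/2}+C_n)/t_{j+1}.
\end{equation}
Given $R\geq1$, choose $n$ and then $K$ so large that the right side is at most $e^{-\mu R}K/t_{j+1}$. Then
\[
|w_{j+1}(x)|\le K\rho_{p+2}(x)/t_{j+1}\qquad\text{for }x\le R,
\]
and \eqref{e:C0} holds. By \eqref{e:edge}, the ratio $|A_j/\cA(j/T)|$ lies in $[\frac12,2]$ for large $L$. Since $\log|\cA|$ is uniformly continuous, the ratio at $j+1$ lies in $[\frac13,3]$. Thus $B(j+1,C_0K)$ holds.

We may now apply Proposition \ref{p:edge} at time $j+1$. It gives
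\[
|w_{j+1}(x)|\le C(C_0K/R+1)\rho_{p+2}(x)/t_{j+1}\qquad\text{for }x\ge R .
\]
The constant $C$ is independent of $R$, $n$ and $K$. If $R\ge2CC_0$ and $K\ge2C$, we obtain \eqref{e:ind} at $j+1$. This completes the induction.

Let $\theta(t)$ interpolate the $\theta_j$ linearly. Part (i) follows from \eqref{e:ind} and the short-time estimates, and part (iv) from Proposition \ref{p:wake}. By (i) under (W1), and by Proposition \ref{p:wake} under (W2), the solution stays in the ball where $f$ was not modified.

\subsection{Position and phase}

From here on constants may depend on $K$, $L$ and $u_0$. We claim that $j^{p+1/2}\partial^pY_j(0)$ converges. For $p=1$ this follows from \eqref{e:G1} and dominated convergence, because $\|\jb xZ_0\|_{L^1}+\sum_i\|\jb xh_i\|_{L^1}<\infty$. For $p=0$, the proof of Lemma \ref{l:refl} gives
\[
G_r*h_i(0)=G_r(0)\int h_i+O(r^{-3/2}|A_i|\jb{\sigma_i}^2).
\]
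The errors with $i<j/2$ sum to $O(j^{-1}\log^2j)$. Since $Z_0\in L^1$, $\sum_i|\int h_i|<\infty$ and $\sqrt r\,G_r(x)\to(4\pi\alpha)^{-1/2}$ boundedly, the claim follows in this case too.

By \eqref{e:Aj} and \eqref{e:Asize} we conclude that
\begin{equation}\label{e:Ainf}
A_j=A_\infty j^{-p-1/2}(1+o(1)),\qquad A_\infty\ne0 .
\end{equation}
The function $\eta\sigma(t)-i\phi(t)$ is a continuous logarithm of $A(\theta(t))$, and $|\dot\theta|\le C/t$. Part (ii) follows.\qed

\section{The universal correction --- proof of Theorem \ref{t:main}(iii)}\label{s:corr}

Let $p=1$, and put $h_i=0$ for $i<0$. For $j>T$, formulas \eqref{e:c} and \eqref{e:csmall} give
\[
\frac b2A_j=G_j'*Z_0(\sigma_j)+\sum_{-\infty<i<j}G_{j-1-i}'*(h_i-h^{\theta_j})(\sigma_j)+O(j^{-5/2}).
\]
We insert \eqref{e:G1} and write $\sfm_j[h]=\int(y-\sigma_j+y_*)h(y)\,dy$. The errors are as follows.
\begin{itemize}
\item The terms $g_r$ contribute $O(j^{-5/2})$, by \eqref{e:g}.
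\item The sources $h_i$ with $i<j/2$ contribute $O(j^{-5/2}\log^3j)$.
\item The initial data contribute at most $Cj^{-2}\int\jb y^2\min\{1,\jb y/\sqrt j\}|Z_0|\,dy+Cj^{-5/2}\log^3j$. This is $o(j^{-2})$, since $\jb y^2Z_0\in L^1$.
\end{itemize}
By Lemma \ref{l:old}, $\int Y_j\to0$, that is, $\int Z_0+\sum_i\int h_i=0$. So $m_\infty=\sfm_j[Z_0]+\sum_i\sfm_j[h_i]$ does not depend on $j$. We arrive at
\begin{gather}
\frac b{2\gamma_*}A_j=m_\infty j^{-3/2}+\sum_{i\in\mathbb Z}\Xi_{j,i}+o(j^{-2}),\label{e:Xi}\\
\Xi_{j,i}=1_{i<j}\,(j-i)^{-3/2}\big(\sfm_j[h_i]-\sfm_j[h^{\theta_j}]\big)-j^{-3/2}\sfm_j[h_i].\notag
\end{gather}

Let $i=\lfloor sj\rfloor$ with $s\neq0$ fixed. By \eqref{e:F}, \eqref{e:mom}, \eqref{e:Ainf} and part (ii),
\[
j^{3/2}\sfm_j[h_i]\to-\alpha bA_\infty\mathsf h(s),\qquad j^{3/2}\sfm_j[h^{\theta_j}]\to-\alpha bA_\infty\mathsf h(1),
\]
where, for a constant $\beta_*$,
\[
\mathsf h(s)=s^{-3/2}\Big(\beta_*-\frac3{2\eta}\log s\Big)1_{s>0}.
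\]
The quantity $j^3|\Xi_{j,i}|$ has an integrable majorant in $s$. It is $O(|s|^{-1/2}\jb{\log|s|})$ near $0$ and $O(|s|^{-3/2}\jb{\log|s|})$ at infinity. Near $s=1$ it is $O(|1-s|^{-1/2})$, by \eqref{e:g}. Hence $j^2\sum_i\Xi_{j,i}\to-\alpha bA_\infty I[\mathsf h]$, where
\[
I[\mathsf h]=\int_\R\Big(1_{s<1}(1-s)^{-3/2}\big(\mathsf h(s)-\mathsf h(1)\big)-\mathsf h(s)\Big)ds .
\]
For $-1<\Re z<0$, the number $I[s_+^{z-1}]$ is the analytic continuation of the Beta integral $\int_0^1s^{z-1}(1-s)^{-3/2}ds$. Thus
\[
I[s_+^{z-1}]=\frac{\Gamma(z)\Gamma(-\frac12)}{\Gamma(z-\frac12)} .
\]
This function vanishes at $z=-\frac12$, where its derivative is $-\Gamma(-\frac12)^2=-4\pi$. So the nonuniversal constant $\beta_*$ drops out, and $I[\mathsf h]=6\pi/\eta$.

Comparing \eqref{e:Xi} with \eqref{e:Ainf} identifies $A_\infty=2\gamma_*m_\infty/b$. Since $2\gamma_*\alpha=(2\sqrt{\pi\alpha})^{-1}$, we obtain
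\[
A_j=A_\infty j^{-3/2}\Big(1-\frac{3\sqrt\pi}{\eta\sqrt{\alpha j}}+o(j^{-1/2})\Big).
\]
The real and imaginary parts of the logarithm give part (iii).\qed

\section{Examples and discussion}\label{s:disc}

\textbf{Stationary fronts with a constant wake.} Assume the hypotheses of \cite{AS} or \cite{Av}. They give Hypotheses \ref{h:1}--\ref{h:3} directly, with (S), (W1) and $p=1$. They also state that, in the weighted space, the linearization has no eigenvalue with $\Re\lambda\ge0$ and no bounded solution at $\lambda=0$.

To verify Hypothesis \ref{h:4}, expand a Floquet solution into Fourier modes in time. Each mode solves the eigenvalue ODE with $\Re\lambda\ge0$. If $\lambda\ne0$, no spatial exponent at $+\infty$ has real part $-\eta$. The mode is then an eigenfunction in the weighted space, and vanishes. If $\lambda=0$, then $e^{\eta x}w$ is asymptotically affine. Subtracting a multiple of $q_x$ leaves a bounded solution, which vanishes. Theorem \ref{t:main} therefore applies to every front covered by \cite{AS,Av}.

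\textbf{The complex Ginzburg--Landau equation --- proof of Theorem \ref{t:cgl}.} Put $\sfd=1+i\beta_1$ and $\beta=(\beta_1,\beta_2)$. The function $u=e^{ix}U$ solves a real system of the form \eqref{e:lab}. At the speed $c_*=2|\sfd|$, the dispersion relation of \eqref{e:cgl} is $\lambda=i\beta_1+\sfd(\nu-\nu_*)^2$ with $\nu_*=-|\sfd|/\sfd$. So Hypothesis \ref{h:1} holds for $u$, with
\[
\eta=|\sfd|^{-1},\qquad k_*=1+\Im\nu_*,\qquad\omega_*=c_*+\beta_1\neq0,\qquad\alpha=\sfd .
\]

The profile equation is $\sfd Q''+c_*Q'+\bar\sfd Q-(1+i\beta_2)|Q|^2Q=0$. It reduces to a three-dimensional system for $(|Q|,Q'/Q)$. At $\beta=0$, the point $(1,0)$ is a hyperbolic equilibrium with eigenvalues $-1\pm\sqrt3$ and $-2$. Its unstable manifold contains the positive critical Fisher--KPP front. For small $\beta$ the equilibrium persists as a plane wave $r_-e^{ik_-x}$, and the unstable manifold still enters the basin of the sink $Q=0$. We obtain a front that depends continuously on $\beta$, with
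\[
Q=r_-e^{ik_-x}(1+O(e^{x/2}))\ \text{ at }-\infty,\qquad Q=(a+bx)e^{\nu_*x}+O(e^{-2x})\ \text{ at }+\infty .
\]
At $\beta=0$ we have $b=\int e^xQ^3dx>0$. So $b\ne0$ for small $\beta$, and Hypothesis \ref{h:2} holds for $q=Q(x)e^{i(x+\omega_*t)}$.

In the variable $u$ the wake is a wave train of wavenumber $1+k_-\neq0$. In polar coordinates its linearization has constant coefficients. At $\beta=0$, in the comoving frame, the spectral curves are $2i\ell-\ell^2$ and $2i\ell-\ell^2-2$. The critical curve passes through the origin for all $\beta$, by gauge invariance. Hence (W2) holds for small $\beta$, with $c_\mathrm g$ close to $-2$.

After the factor $e^{i(x+\omega_*t)}$ is removed, the linearization at the front is autonomous. As above, Hypothesis \ref{h:4} reduces to its eigenvalue ODE with $\Re\lambda\ge0$. Large $|\lambda|$ are excluded by sectoriality, uniformly in small $\beta$. So we restrict $\lambda$ to a compact set.

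At $\beta=0$ the spatial exponents at $-\infty$ are $-1\pm\sqrt{1+\lambda}$ and $-1\pm\sqrt{3+\lambda}$. For small $\beta$, the solutions that are $O(e^{-x})$ at $-\infty$ thus form a two-dimensional space $E^-$, continuous in $(\lambda,\beta)$. At $\lambda=0$ it is spanned by the symmetry modes $Q'$ and $iQ$, as required.

For $\lambda\ne0$, the solutions allowed at $+\infty$ form a two-dimensional space $E^+$, with exponents $\nu_*-\sqrt{\lambda/\sfd}$ and $\bar\nu_*-\sqrt{\lambda/\bar\sfd}$. These exponents are close to each other, and the coefficients converge like $|Q|^2=O(e^{-3x/2})$. So a basis of $E^+$ is given by Volterra equations, and is continuous in $(\lambda,\beta)$ up to $\lambda=0$. At $\beta=0$, writing the perturbation as $e^{-x}(h_1+ih_2)$ gives
\[
h_1''-3Q^2h_1=\lambda h_1,\qquad h_2''-Q^2h_2=\lambda h_2 .
\]
Multiplying by $\bar h_1$ and $\bar h_2$ and integrating shows that $E^-\cap E^+=\{0\}$ for all $\Re\lambda\ge0$, including $\lambda=0$. By compactness this persists for small $\beta$, and Hypothesis \ref{h:4} holds.\qed

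\textbf{A front at the transition.} The equation $U_t=U_{xx}+U(1-|U|^2)(1+3|U|^2)$ for $U\in\mathbb C$ has the front $Q=(1+e^{2x})^{-1/2}$ with speed $2$. Here $b=0$. The linearization again splits into two Schr\"odinger operators. They are nonpositive, because their zero modes $e^xQ'$ and $e^xQ$ do not change sign. The remaining checks are the same as for $\beta=0$ above. Theorem \ref{t:main} thus gives selection by complex-valued data, with the delay $\frac12\log t$.

\textbf{Limitations.} Like the theorems of \cite{AS,Av}, our result is local in the initial data, and it assumes existence and spectral stability of the front. For the Swift--Hohenberg equation it reduces selection to these spectral and existence questions, which we have not settled. The pulled FitzHugh--Nagumo fronts of \cite{ACRS2} are not covered, because one component does not diffuse and we use parabolic smoothing. We also do not treat unstable wakes or the case $\omega_*=0\ne k_*$, and we have not computed the $t^{-1/2}$ term when $p=0$.

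\end{document}
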